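\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\MF}{\mathsf{MF}}
\newcommand{\Jac}{\mathsf{Jac}}
\newcommand{\KS}{\mathsf{KS}}
\newcommand{\Der}{\mathsf{Der}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Hom}{\mathsf{Hom}}
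\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\Cl}{\mathsf{Cl}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\odd}{\mathsf{odd}}
\newcommand{\soc}{\mathsf{soc}}

\title{Categorical primitive forms and a Torelli theorem\\ for matrix factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
{\sc Abstract:} Let $W$ be an isolated hypersurface singularity. We prove that a smooth and proper Calabi-Yau category has the genus zero invariants of Saito's theory of $W$ if and only if it is Morita equivalent to $\MF(W)$ or to $\MF(W+z^2)$. The ``if'' part is the comparison theorem of C\u ald\u araru-Li-Tu and Tu. Isomorphisms of the Frobenius manifolds lift uniquely to equivalences of categories with primitive forms, once the parity is fixed. We also show that three- and four-point functions suffice to recognize categories of matrix factorizations.
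\end{quote}

\section{Introduction}

\paragraph{From categories to invariants.}
Kontsevich's homological mirror symmetry program~\cite{Kon} calls for enumerative invariants attached to a Calabi-Yau category. In genus zero they can be built from the cyclic homology of a versal deformation, by imitating K.~Saito's theory of primitive forms~\cite{SaiK}:
\begin{equation}\label{eq:arrow}
\left\{\begin{array}{c}\text{smooth, proper CY categories}\\ \text{with a primitive form}\end{array}\right\}
\longrightarrow
\left\{\begin{array}{c}\text{formal Frobenius}\\ \text{manifolds}\end{array}\right\}.
\end{equation}
Categorical primitive forms were defined by C\u ald\u araru-Li-Tu~\cite{CLT}. Their main theorem says that $\MF(\frac1{n+1}x^{n+1})$ has one primitive form up to scalars, and that \eqref{eq:arrow} sends it to Saito's Frobenius manifold of the $A_n$ singularity. Tu~\cite{Tu1} extended the comparison to all isolated hypersurface singularities. The map \eqref{eq:arrow} has since been studied for categories with semisimple Hochschild cohomology by Amorim-Tu~\cite{AT}, and for Landau-Ginzburg orbifolds by Tu~\cite{Tu2}, Basalaev~\cite{Bas} and He-Li~\cite{HL}.

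\paragraph{From invariants to categories.}
These works start from a category and compute its invariants. In general one cannot go back. For example, the potential of a K3 surface is cubic for degree reasons, and it is the same for all K3 surfaces.

Two kinds of reconstruction results are known for matrix factorizations. Hua-Keller~\cite{HK} and Kalck~\cite{Kal} recover a hypersurface singularity from its dg category, so they compare categories already known to be of this form. Seidel~\cite{Sei} and Efimov~\cite{Efi} recognize a category of matrix factorizations from a generator whose cohomology is an exterior algebra with known higher products. Neither applies to an abstract category of which only the invariants are given.

\paragraph{The present paper.}
We strengthen the comparison theorem to a characterization. Let $W$ be any isolated hypersurface singularity, not necessarily quasi-homogeneous. We prove the following.
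\begin{itemize}
\item[(1)] \emph{A smooth and proper Calabi-Yau category has a primitive form with the genus zero invariants of Saito's theory of $W$ if and only if it is Morita equivalent to $\MF(W)$ or $\MF(W+z^2)$} (Theorem~\ref{thm:torelli}). The two cases are told apart by the parity of the Hochschild homology.
\item[(2)] \emph{For such categories, of a fixed parity, the map \eqref{eq:arrow} is bijective on isomorphisms} (Theorem~\ref{thm:strong}). Along the way we show that the group of autoequivalences of $\MF(W)$ is finite, and is generated by the shift and the changes of coordinates preserving $W$.
\item[(3)] \emph{Whether a category with a primitive form is equivalent to some $\MF(W)$ is decided by a rank condition on its three- and four-point functions} (Theorem~\ref{thm:recognition}).
\end{itemize}
In type $A_n$ the condition in (3) asks that the Hochschild cohomology be $\C[x]/(x^n)$ and that $\langle x,x,x^{n-1},x^{n-1}\rangle\neq0$. These are the invariants computed in~\cite{CLT}, where they are used to determine the potential. We find that they determine the category, up to parity.

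\paragraph{Legendre transforms.}
Our main tool is a splitting theorem for arbitrary $A_\infty$ algebras, with no smoothness, properness or Calabi-Yau hypothesis (Theorem~\ref{thm:splitting}). Suppose that $A$ has a deformation over $\C[[t_1,\dots,t_N]]$ whose Kodaira-Spencer classes $X_j$ are nilpotent at $t=0$ and satisfy
\[ t_j+\partial_jW(X_1,\dots,X_N)=0,\qquad 1\le j\le N .\]
Then $\MF(W)$ is a tensor factor of $A$, up to Morita equivalence. To prove this we construct a transform of deformations which exchanges the parameters with the Kodaira-Spencer classes. After the transform, the relations say that the deformation is trivial except for a scalar curvature $W$.

The idea of viewing a family of categories as a Lagrangian in a cotangent bundle, and of applying Legendre transforms to it, comes from the work of Kapustin-Rozansky~\cite{KR} on Rozansky-Witten theory. Our transform is modeled on the stabilized residue field used by Dyckerhoff~\cite{Dyc}, and its inversion formula is a form of Kn\"orrer periodicity~\cite{Kno}. Serre duality enters as in Ganatra's automatic generation argument~\cite{Gan}. The commutative counterparts of (2) and (3), for $F$-manifolds with smooth spectral cover, are in Hertling's book~\cite{Her}.

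\paragraph{Three-point functions alone.}
We do not know whether the four-point condition can be omitted.

\begin{Question}\label{q}
Suppose that the Hochschild cohomology of a smooth and proper Calabi-Yau category is even and isomorphic to the Jacobian ring of an isolated singularity. Is the category Morita equivalent to $\MF(W)$ for some $W$?
\end{Question}

\noindent Without the Calabi-Yau hypothesis even the splitting fails in this generality; see the end of Section~\ref{sec:torelli}.

\paragraph{Contents of the paper.}
Section~\ref{sec:legendre} constructs the Legendre transform and proves the splitting theorem. Statements (1) and (3) are proved in Section~\ref{sec:torelli}, and statement (2) in Section~\ref{sec:equivalences}.

\paragraph{Notations and Conventions.}
The ground field is $\C$. All $A_\infty$ algebras are $\Z/2\Z$-graded and strictly unital, with non-zero cohomology. We represent a category by the endomorphism algebra of a split-generator, and write $\sim$ for Morita equivalence. Signs are shifted, so an associative algebra has $\mu_2(a,b)=(-1)^{|a|}ab$. Hochschild cochains are reduced. A proper algebra is called Calabi-Yau if $A^\vee\cong A[d]$ as bimodules for some $d$. A cyclic structure, or a Calabi-Yau structure in the sense of~\cite{CLT}, gives such an isomorphism.

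\section{The Legendre transform of $(A,\cA)$}\label{sec:legendre}

In this section $A$ is any $A_\infty$ algebra, possibly of infinite dimension. We define the Legendre transform of a deformation of $A$ and use it to split off tensor factors.

\paragraph{Deformations.}
Write $t=(t_1,\dots,t_N)$. A \emph{deformation} $\cA$ of $A$ over $\C[[t]]$ is a $\C[[t]]$-linear, strictly unital, curved $A_\infty$ structure $\mu=(\mu_k)_{k\ge0}$ on $A[[t]]$ which reduces to that of $A$ modulo $(t)$. Isomorphisms of deformations are $\C[[t]]$-linear, strictly unital $A_\infty$ morphisms $(f_k)_{k\geq 0}$ which reduce to the identity. They are the gauge equivalences in the Hochschild complex.

The cohomology $HH^*(\cA)$ of $CC^*(A)[[t]]$, with differential $\delta=[\mu,-]$, is a graded commutative $\C[[t]]$-algebra. A vector field $v$ has the Kodaira-Spencer class $\KS(v)=[v(\mu)]$. For $g\in(t)$ we denote by $\cA+g$ the deformation obtained by adding $g\bone$ to $\mu_0$. It has the same Hochschild complex and cup product as $\cA$, and its Kodaira-Spencer classes are $\KS(v)+v(g)$.

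\begin{Lemma}\label{lem:euler}
Let $E=\sum t_j\,\partial/\partial t_j$. If $E(\mu)=\delta\psi$ for a cochain $\psi$ vanishing at $t=0$, then $\cA$ is isomorphic to the trivial deformation $A[[t]]$.
\end{Lemma}

\begin{proof}
The hypothesis is preserved by a gauge transformation $f$, because $E(f)f^{-1}$ vanishes at $t=0$. Use superscripts for the degree in $t$, and suppose that $\mu=\mu^{(0)}+\mu^{(r)}+\cdots$ with $r\geq1$. Since $\psi^{(0)}=0$, the hypothesis gives $r\mu^{(r)}=[\mu^{(0)},\psi^{(r)}]$. So $\mu^{(r)}$ is removed by a gauge transformation which is the identity modulo $(t)^r$. The product of these transformations converges.
\end{proof}

\paragraph{Stabilization.}
Let $\Lambda_\eta$ be the exterior algebra on odd generators $\eta_1,\dots,\eta_N$. The matrix superalgebra $\End(\Lambda_\eta)$ is generated by the multiplications $\eta_j$ and the contractions $\eta_j^*$. Extend the operations of $\cA$ linearly to $\cA\otimes\End(\Lambda_\eta)$. Give $t_j,\eta_j,\eta_j^*$ the weights $2,1,-1$. If $\alpha$ is an odd element all of whose terms have positive weight, and $\phi$ is a $\C[[t]]$-linear cochain of $\cA$, the sum
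\[
\phi^\alpha(a_1,\dots,a_k)=\sum\phi(\alpha,\dots,\alpha,a_1,\alpha,\dots,\alpha,a_k,\alpha,\dots,\alpha)
\]
converges. The map $\phi\mapsto\phi^\alpha$ commutes with the insertion of cochains into one another. In particular $\mu^\alpha$ is again a curved $A_\infty$ structure.

Put $\kappa=\sum t_j\eta_j^*$. Let $K=\C[[t]]\otimes\Lambda_\eta$ be the Koszul algebra, with differential $[\kappa,-]$, and let $\fj\subset K$ be the ideal generated by all $t_j$ and $\eta_j$.

\begin{Definition}
A \emph{Koszul element} of $\cA$ is an odd element $\alpha=\kappa+a$, with $a\in A\,\widehat\otimes\,\fj$, such that $\mu_0^\alpha=0$. The \emph{stabilization} $\St(\cA)$ is the uncurved $A_\infty$ algebra $\big(\cA\otimes\End(\Lambda_\eta),\mu^\alpha\big)$, regarded as an algebra over $\C$.
\end{Definition}

\begin{Lemma}\label{lem:koszul}
Koszul elements exist. Up to quasi-isomorphism, $\St(\cA)$ depends only on the isomorphism class of $\cA$.
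\end{Lemma}

\begin{proof}
By strict unitality, twisting by $\kappa$ only adds the commutator with $\kappa$ to the differential. Hence $\mu^\kappa$ preserves $A\,\widehat\otimes\,K$. The complexes $\fj^r/\fj^{r+1}$ are acyclic for $r\ge1$, and therefore so are the complexes $A\otimes\fj^r/\fj^{r+1}$.

Suppose that $\mu_0^{\kappa+a}$ vanishes modulo $\fj^r$; for $r=1$ take $a=0$. The relation $\mu_1^{\kappa+a}(\mu_0^{\kappa+a})=0$ shows that its class in $A\otimes\fj^r/\fj^{r+1}$ is closed. It is thus exact, and correcting $a$ in order $r$ removes it. This proves existence.

The Koszul elements are the objects of an $A_\infty$ category in which every morphism space is $A\,\widehat\otimes\,K$, with the twisted operations. Reduction modulo $\fj$ is a strict functor from this category to $A$. By the same acyclicity it is a quasi-isomorphism on morphism complexes, so any two objects are isomorphic. They remain isomorphic in the larger category whose morphism spaces are $\cA\otimes\End(\Lambda_\eta)$. Their endomorphism algebras there are consequently quasi-isomorphic.

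Finally, let $f$ be an isomorphism of deformations. By strict unitality
\[\sum_{k\geq 0} f_k(\alpha,\dots,\alpha)=\kappa+\sum_{k\geq 0} f_k(a,\dots,a).\]
This is a Koszul element of the target, and twisting $f$ gives an isomorphism of the two stabilizations.
\end{proof}

We use the same construction over $\C[[y]]$, $y=(y_1,\dots,y_N)$, with odd generators $\xi_j$. For $W=\sum y_jw_j\in(y)^2$ set
\[ A_W:=\St(\C[[y]]+W). \]
A Koszul element is $\beta=\sum(y_j\xi_j^*+w_j\xi_j)$, and $\beta^2=W$. Thus $A_W$ is the dg endomorphism algebra of the stabilized residue field in $\MF(W)$.

\begin{Lemma}\label{lem:product}
For every $A_\infty$ algebra $D$, the algebra $\St(D[[y]]+W)$ is quasi-isomorphic to $D\otimes A_W$.
\end{Lemma}

\begin{proof}
With the Koszul element $\beta$, the stabilization is the $y$-adic completion of $D\otimes A_W$. Write elements in terms of the monomials $\xi_I\xi^*_J$, and filter both algebras by $|J|$. This filtration is finite. On the associated graded complexes only the differential of $D$ and the Koszul differential $\xi_j\mapsto y_j$ remain. Both are therefore quasi-isomorphic to their common subcomplex $D\otimes\Lambda_{\xi^*}$.
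\end{proof}

\paragraph{The transform and its inverse.}
Fix a Koszul element $\alpha=\kappa+a$ of $\cA$ and put $D=\St(\cA)$. The operations of $D$ are $\C[[t]]$-linear, so $t_j\bone$ can be used as a curvature term.

\begin{Definition}
The \emph{Legendre transform} of $\cA$ is the deformation $\cD$ of $D$ over $\C[[y]]$ with
\[\mu_0^{\cD}=-\sum_j t_jy_j\bone,\qquad \mu_k^{\cD}=\mu_k^\alpha\quad(k\ge1).\]
\end{Definition}

Write $X_j=\KS(\partial/\partial t_j)\in HH^{\ev}(\cA)$.

\begin{Proposition}\label{prop:inversion}
If the images of $X_1,\dots,X_N$ in $HH^*(A)$ are nilpotent, then $\St(\cD)\sim A$.
\end{Proposition}

\begin{proof}
Use the Koszul element $\sum(y_j\xi_j^*-t_j\xi_j)$ of $\cD$. Twisting by it cancels the curvature, and otherwise only adds to the differential the derivation $\xi_j\mapsto y_j$, $\xi_j^*\mapsto-t_j$. We obtain strict morphisms
\[ \St(\cD)\longleftarrow D\otimes\Lambda_{\xi^*}\longrightarrow D/(t)D .\]
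The left one is a quasi-isomorphism because the Koszul complex of $y$ contracts onto $\C$. The right one is a quasi-isomorphism because $t$ is a regular sequence on $D$.

Let $\bar a\in A\otimes\Lambda_\eta^{\ge1}$ be the reduction of $a$ modulo $(t)$. Then $D/(t)D$ is the endomorphism algebra of the one-sided twisted complex $L=(A\otimes\Lambda_\eta,\bar a)$. It remains to prove that $L$ split-generates $\Perf(A)$.

Let $\Lambda_j$ be the exterior algebra on $\eta_1,\dots,\eta_j$, and obtain $\bar a_j$ from $\bar a$ by setting the other generators to zero. It defines a twisted complex $L_j=(A\otimes\Lambda_j,\bar a_j)$, with $L_0=A$ and $L_N=L$. It also defines a subalgebra $B_j=(A\otimes\Lambda_j,\mu^{\bar a_j})$ of $\End(L_j)$. Write $\bar a_j=\bar a_{j-1}+g_j\eta_j$. The Maurer-Cartan equation says that $g_j$ is closed in $B_{j-1}$, and $L_j$ is, up to shift, the cone of $g_j:L_{j-1}\to L_{j-1}$.

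The coefficient of $t_j$ in the equation $\mu_0^\alpha=0$ shows that the image of $[g_j]$ in $H^*(A)$ is $\pm[\partial\mu_0/\partial t_j|_{t=0}]$. Up to sign this is the image of $X_j$ under the ring homomorphism $HH^*(\cA)\to HH^*(A)\to H^*(A)$, so it is nilpotent. The kernel of $H^*(B_{j-1})\to H^*(A)$ is nilpotent too, since its classes have representatives in $A\otimes\Lambda_{j-1}^{\geq1}$. Hence $[g_j]^r=0$ for some $r$. The cone of $[g_j]^r$ is then $L_{j-1}\oplus L_{j-1}[1]$, and it is an iterated extension of copies of the cone of $g_j$. So $L_j$ split-generates $L_{j-1}$, and we conclude by induction.
\end{proof}

Multiples of the unit define a ring homomorphism $\C[[t,y]]\to HH^*(\cD)$. We denote a power series and its image by the same letter. Note that cochains of $\cD$ are required to be linear over $\C[[y]]$, but not over $\C[[t]]$.

\begin{Proposition}\label{prop:exchange}
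The Kodaira-Spencer classes of $\cD$ are $\KS(\partial/\partial y_j)=-t_j$. There is a homomorphism of $\C[[t]]$-algebras $\rho:HH^*(\cA)\to HH^*(\cD)$ with $\rho(X_j)=y_j$.
\end{Proposition}

\begin{proof}
The first claim follows from the definition. Set $\rho(\phi)=\phi^\alpha$. This cochain is reduced and $\C[[t]]$-linear, so it vanishes when $\mu_0^{\cD}$ is one of its inputs. As twisting commutes with insertions, $\rho$ preserves the differential and the cup product.

The operator $\partial_j=\partial/\partial t_j$ on $D=A[[t]]\otimes\End(\Lambda_\eta)$ is a reduced cochain of $\cD$ of length one. Its bracket with a $\C[[t]]$-linear cochain differentiates the structure constants. Therefore
\begin{equation}\label{eq:derivation}
[\partial_j,\mu^{\cD}]=\partial_j(\mu^\alpha)-y_j\bone=(\partial_j\mu)^\alpha+[\mu^{\cD},\partial_j\alpha]-y_j\bone ,
\end{equation}
where $\partial_j\alpha$ is viewed as a cochain of length zero. So $(\partial_j\mu)^\alpha-y_j\bone$ is exact.
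\end{proof}

\paragraph{The splitting theorem.}
We can now turn relations among the Kodaira-Spencer classes into a tensor decomposition.

\begin{Theorem}\label{thm:splitting}
Let $\cA$ be a deformation of $A$ over $\C[[t_1,\dots,t_N]]$ whose Kodaira-Spencer classes $X_j$ have nilpotent images in $HH^*(A)$. Suppose that $P_1,\dots,P_N\in\C[[t]][y]$ vanish at the origin and satisfy
\[ P_i(t,X)=0\ \text{ in }HH^*(\cA),\qquad \det\Big(\frac{\partial P_i}{\partial t_j}(0,0)\Big)\ne0 .\]
Then there is a unique $W\in(y)^2$ such that the $P_i$ and the $t_j+\partial_jW(y)$ generate the same ideal of $\C[[t,y]]$, and
\[ A\sim D\otimes A_W,\qquad D=\St(\cA).\]
\end{Theorem}

\begin{proof}
By the implicit function theorem, the ideal $(P_1,\dots,P_N)$ is generated by elements $t_j+f_j(y)$, for unique $f_j\in(y)$. Proposition~\ref{prop:exchange} shows that this ideal maps to zero in $HH^*(\cD)$. Choose cochains $\psi_j$ with $(t_j+f_j)\bone=\delta\psi_j$.

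Let $E=\sum y_j\,\partial/\partial y_j$, and define $W\in(y)^2$ by $E(W)=\sum y_jf_j$. The structure map $\mu'$ of $\cD-W$ satisfies
\[ E(\mu')=-\sum y_j(t_j+f_j)\bone=\delta\Big(-\sum y_j\psi_j\Big).\]
By Lemma~\ref{lem:euler} the deformation $\cD-W$ is trivial. The trivialization is strictly unital, so it is also an isomorphism $\cD\cong D[[y]]+W$. Proposition~\ref{prop:inversion} and Lemmas~\ref{lem:koszul} and~\ref{lem:product} now give
\[ A\sim\St(\cD)\simeq\St(D[[y]]+W)\simeq D\otimes A_W .\]

In particular $H^*(D)\neq0$, so the unit of $HH^*(D)$ is non-zero. The Kodaira-Spencer classes of the trivial deformation $\cD-W$ vanish. They are the scalars $-t_j-\partial_jW=f_j-\partial_jW$ in $HH^*(\cD-W)\cong HH^*(D)[[y]]$. Hence $f_j=\partial_jW$.
\end{proof}

\section{Categories with Saito's invariants}\label{sec:torelli}

In this section we apply the splitting theorem to versal deformations. For smooth and proper Calabi-Yau algebras the complementary factor $D$ turns out to be trivial, up to a Clifford algebra.

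\paragraph{Versal deformations and $F$-manifolds.}
A deformation $\cA$ of $A$ over $R=\C[[s_1,\dots,s_\nu]]$ is \emph{versal} if $\KS:\Der(R)\to HH^{\ev}(\cA)$ and the induced map $\Der(R)\otimes_R\C\to HH^{\ev}(A)$ are isomorphisms. This covers both the setting of~\cite{CLT}, where $HH^{\odd}(A)=0$, and that of~\cite{Tu2}. We write
\[ \cO_A=HH^{\ev}(\cA). \]
It is a commutative $R$-algebra, free of rank $\nu$, with fiber $HH^{\ev}(A)$. Let $M_A$ be the formal spectrum of $R$, with the product of vector fields induced by $\KS$. We call it the \emph{$F$-manifold} of $A$. An isomorphism of $F$-manifolds is an isomorphism of formal manifolds which preserves the product.

A categorical primitive form $\zeta\in HC^-_*(\cA)$ adds to $M_A$ the flat metric $\langle u\nabla_v\zeta,u\nabla_w\zeta\rangle_{\mathsf{hres}}$, where $\nabla$ is the Getzler-Gauss-Manin connection. The result is a Frobenius manifold, and the genus zero invariants are the Taylor coefficients of its potential in flat coordinates. These constructions are Morita invariant; see~\cite{She} and~\cite[Section 2]{Tu2}.

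\paragraph{Isolated singularities.}
Let $W\in(x)^2\subset\C[[x_1,\dots,x_N]]$ have a finite dimensional Jacobian ring $\Jac(W)$. We allow $N=0$. Choose representatives $\phi_1,\dots,\phi_\nu$ of a basis of $\Jac(W)$, and put
\[ F=W+\sum s_a\phi_a,\qquad \Jac(F)=R[[x]]/(\partial_{x_1}F,\dots,\partial_{x_N}F).\]
The ring $\Jac(F)$ is regular of dimension $\nu$, and $v\mapsto v(F)$ identifies it with $\Der(R)$. This defines an $F$-manifold $M_W$. Up to isomorphism it is independent of the choices, and it is unchanged when a square is added to $W$~\cite[Chapter 5]{Her}. Saito's primitive forms exist~\cite{SaiM} and make $M_W$ a Frobenius manifold~\cite{SaiK,ST}. The Frobenius manifolds obtained from $W$ and from $W+z^2$ are the same.

We use the following results.
\begin{itemize}
\item[(D)] (Dyckerhoff~\cite{Dyc}.) The algebra $A_W$ is smooth, proper and Calabi-Yau, and $\Perf(A_W)$ is equivalent to $\MF(W)$. Multiplication by functions is an isomorphism $\Jac(W)\to HH^*(A_W)$, and $HH_*(A_W)$ lies in the parity of $N$.
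\item[(K)] (Kn\"orrer~\cite{Kno}.) $\MF(W+z_1^2+z_2^2)$ is equivalent to $\MF(W)$.
\item[(T)] (Tu~\cite{Tu1}.) The categorical primitive forms of $\MF(W)$ are in bijection with Saito's primitive forms of $W$, and the corresponding Frobenius manifolds are isomorphic.
\end{itemize}
The identification $M_{A_W}=M_W$ can be seen directly. Deform $A_W$ by adding the central element $F-W$ to its curvature. Then $\KS(v)=v(F)$, and the computation \eqref{eq:derivation} shows that the $\partial_{x_j}F$ are exact. The Hochschild cohomology of this deformation is free over $R$, because $HH^*(A_W)$ is even. By (D) and Nakayama's lemma it equals $\Jac(F)$.

\paragraph{The complementary factor.}
Let $\Cl_1$ be the Clifford algebra on one odd generator. It is quasi-isomorphic to $A_{z^2}$, and $\Cl_1\otimes A_W\simeq A_{W+z^2}$.

\begin{Proposition}\label{prop:factor}
Suppose that $A\sim D\otimes A_W$, where $W$ is an isolated singularity, and that $\dim HH^{\ev}(A)=\dim\Jac(W)$. Then $HH^{\ev}(D)=\C$. If $A$ is smooth, proper and Calabi-Yau, then $D\sim\C$ or $D\sim\Cl_1$.
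\end{Proposition}

\begin{proof}
Since $A_W$ is smooth and proper, the K\"unneth formula gives $HH^*(A)\cong HH^*(D)\otimes\Jac(W)$. This proves the first claim.

For the second, replace $D$ by a dg algebra. Write $D^e=D\otimes D^{\mathsf{op}}$, let $\Delta$ be the diagonal bimodule of $D$, and let $V=H^*(A_W)$. The algebra $D\otimes A_W$ is smooth, proper and Calabi-Yau. Hence $D$ is proper. As $V$ is finite dimensional, perfect bimodules over $D\otimes A_W$ restrict to perfect $D^e$-modules. So $\Delta\otimes V$ is perfect, and $D$ is smooth.

Restricting the Calabi-Yau isomorphism gives $\Delta^\vee\otimes V^\vee\cong\Delta\otimes V[d]$. The category $\Perf(D^e)$ is Krull-Schmidt, and $\Delta$ is indecomposable by the first claim. Thus $\Delta^\vee$ is a sum of shifts of $\Delta$. Comparing dimensions, it is a single shift $\Delta[e]$. The Serre functor of $\Perf(D^e)$ is therefore $[2e]$, which is the identity. In other words, there is an even functional on $\End^*(\Delta)$ for which
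\begin{equation}\label{eq:serre}
\Hom^*(Y,\Delta)\otimes\Hom^*(\Delta,Y)\longrightarrow\End^*(\Delta)\longrightarrow\C
\end{equation}
is a perfect pairing for every perfect $Y$.

First take $Y=\Delta$. A product of two odd classes in the graded commutative ring $HH^*(D)$ is nilpotent and lies in $HH^{\ev}(D)=\C$, so it is zero. Hence $HH^{\odd}(D)=0$ and $\End^*(\Delta)=\C$.

Next take $Y=D^e$, and put $U=\Hom^*(\Delta,D^e)$. By \eqref{eq:serre} we have $\dim U=\dim H^*(D)$, and the evaluation map $U\otimes\Delta\to D^e$ has a left inverse. Both sides have cohomology of dimension $(\dim H^*(D))^2$, so this map is an isomorphism. Taking endomorphisms, we find that $H^*(D)\otimes H^*(D)^{\mathsf{op}}$ is a matrix superalgebra. Therefore $H^*(D)$ is a simple superalgebra, that is, a matrix superalgebra over $\C$ or over $\Cl_1$~\cite{Wal}. Such an algebra is separable, so it has no higher Hochschild cohomology, and $D$ is formal.
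\end{proof}

\paragraph{The converse of the comparison theorem.}
The implication (1)$\Rightarrow$(2) below is due to~\cite{CLT} in type $A_n$ and to~\cite{Tu1} in general.

\begin{Theorem}\label{thm:torelli}
Let $A$ be a smooth and proper Calabi-Yau $A_\infty$ algebra, and let $W$ be an isolated hypersurface singularity. The following are equivalent.
\begin{itemize}
\item[(1)] $A$ is Morita equivalent to $\MF(W)$ or to $\MF(W+z^2)$.
\item[(2)] $A$ has a versal deformation with a categorical primitive form whose Frobenius manifold is isomorphic to that of one of Saito's primitive forms of $W$.
\item[(3)] $A$ has a versal deformation, and $M_A\cong M_W$ as $F$-manifolds.
\end{itemize}
\end{Theorem}

\begin{proof}
The implication (1)$\Rightarrow$(2) follows from (T), and (2)$\Rightarrow$(3) is obtained by forgetting the metric.

Assume (3). By the Morse lemma, finite determinacy and (K), we may suppose that $W$ is a polynomial in $(x)^3$. Include $x_1,\dots,x_N$ among the $\phi_a$, and call their coefficients $t_1,\dots,t_N$. Identify $M_A$ with $M_W$. This identifies the $R$-algebra $\cO_A$ with $\Jac(F)$, and $\KS(\partial/\partial t_j)$ with $x_j$.

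Restrict $\cA$ to the subspace where the other parameters vanish. There $F=W+\sum t_jx_j$, so the Kodaira-Spencer classes satisfy $t_j+\partial_jW(X)=0$. They are nilpotent at $t=0$. Theorem~\ref{thm:splitting} gives $A\sim D\otimes A_W$, and Proposition~\ref{prop:factor} gives (1).
\end{proof}

\paragraph{Recognizing matrix factorizations.}
One need not know $W$ in advance. The next result holds for all $A_\infty$ algebras.

\begin{Proposition}\label{prop:regular}
Suppose that $A$ has a versal deformation and that $\cO_A$ is a regular local ring. Then $A\sim D\otimes A_W$, where $W$ is an isolated singularity with $\Jac(W)\cong HH^{\ev}(A)$, and $HH^{\ev}(D)=\C$.
\end{Proposition}

\begin{proof}
Put $H=HH^{\ev}(A)=T_0M_A$. Let $\fm\subset H$ and $\fn\subset\cO_A$ be the maximal ideals, and let $N=\dim\fm/\fm^2$. There is an exact sequence
\[ 0\longrightarrow Z\longrightarrow H^\vee\longrightarrow\fn/\fn^2\longrightarrow\fm/\fm^2\longrightarrow0 ,\]
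in which $H^\vee$ is the space of linear forms in $s$. Regularity means that $\dim\fn/\fn^2=\nu$, so $\dim Z=N$. Choose an $N$-dimensional subspace $V\subset H$ for which $Z\to V^\vee$ and $V\to H/(\C+\fm^2)$ are isomorphisms. This is possible because both conditions are open and non-empty on the Grassmannian.

Restrict $\cA$ to $V$, with coordinates $t_1,\dots,t_N$. The local ring $\cO_V=\cO_A\otimes_R\C[[t]]$ maps to the Hochschild cohomology of the restriction, and the Kodaira-Spencer classes come from elements $X_j\in\cO_V$. After adding a linear function of $t$ to the curvature, we may assume that the $X_j$ lie in the maximal ideal. They are then nilpotent in $H$.

By the second condition on $V$ and Nakayama's lemma, the $X_j$ generate $\cO_V$ as a $\C[[t]]$-algebra. By the first condition, each $t_j$ lies in the square of the maximal ideal. So there are relations $P_j(t,X)=0$, with $P_j\in\C[[t]][y]$ congruent to $t_j$ modulo $(t,y)^2$. Theorem~\ref{thm:splitting} gives $A\sim D\otimes A_W$ for some $W$.

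The ring $\cO_V$ has dimension $N$ and is a quotient of $\C[[t,y]]/(t_j+\partial_jW)\cong\C[[y]]$. So it is equal to this ring. Setting $t=0$ gives $\Jac(W)\cong H$. Thus $W$ is isolated, and Proposition~\ref{prop:factor} applies.
\end{proof}

Suppose now that $A$ has a primitive form, and that $H=HH^{\ev}(A)$ is local with maximal ideal $\fm$. Let $\soc\in H$ be the element which is orthogonal to $\fm$ and pairs to $1$ with the unit. The four-point functions define a linear map
\[
\Theta:\ker(\fm\otimes\fm\to\fm)\longrightarrow H^\vee,\qquad \sum_i a_i\otimes b_i\longmapsto\sum_i\langle a_i,b_i,\soc,-\rangle .
\]

\begin{Theorem}\label{thm:recognition}
Let $A$ be a smooth and proper Calabi-Yau $A_\infty$ algebra. The following are equivalent.
\begin{itemize}
\item[(1)] $A$ is Morita equivalent to $\MF(W)$ for some isolated hypersurface singularity $W$.
\item[(2)] $A$ has a versal deformation, and $\cO_A$ is a regular local ring.
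\item[(3)] $A$ has a versal deformation with a categorical primitive form, $HH^{\ev}(A)$ is local, and $\Theta$ has rank at least $\dim\fm/\fm^2$.
\end{itemize}
\end{Theorem}

\begin{proof}
Propositions~\ref{prop:regular} and~\ref{prop:factor} show that (2) implies (1). Conversely, (1) gives $\cO_A\cong\Jac(F)$, which is (2), and it gives a primitive form by (T).

It remains to compare regularity with the rank condition when a primitive form is given and $H$ is local. Use flat coordinates to write $\cO_A=R\otimes H$. The ideal $\fn^2$ is spanned by $(s)\fn$ and the products $a\circ b$ with $a,b\in\fm$. We have $\fn/(s)\fn=H^\vee\oplus\fm$. The structure constants of the product are the third derivatives of the potential, so the class of $a\circ b$ in this quotient is
\[ \big(\langle a,b,\soc,-\rangle,\ ab\big).\]
These classes span a subspace of dimension $\dim\fm^2+\operatorname{rank}\Theta$. Hence
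\[ \dim\fn/\fn^2=\nu+\dim\fm/\fm^2-\operatorname{rank}\Theta .\]
As $\cO_A$ has Krull dimension $\nu$, it is regular exactly when the right hand side is at most $\nu$.
\end{proof}

\begin{Corollary}\label{cor:An}
Let $A$ be a smooth and proper Calabi-Yau $A_\infty$ algebra with $HH^{\ev}(A)\cong\C[x]/(x^n)$, $n\ge2$. If $\langle x,x,x^{n-1},x^{n-1}\rangle\ne0$ for some categorical primitive form, then $A$ is Morita equivalent to $\MF(x^{n+1})$ or to $\MF(x^{n+1}+z^2)$.
\end{Corollary}

\begin{proof}
Here $\soc$ is a non-zero multiple of $x^{n-1}$, so $\Theta(x\otimes x^{n-1})\neq0$. By Theorem~\ref{thm:recognition} we have $A\sim A_W$ with $\Jac(W)\cong\C[x]/(x^n)$. Such a $W$ has corank one and Milnor number $n$. In suitable coordinates it is $x^{n+1}$ plus a sum of squares, and (K) finishes the proof.
\end{proof}

\noindent\textit{Remark.} The factor $D$ cannot be removed without the Calabi-Yau hypothesis. The path algebra $D$ of the $A_2$ quiver is smooth and proper with $HH^*(D)=\C$. So $D\otimes A_W$ has the $F$-manifold $M_W$, but its Hochschild homology is twice as large as that of $A_W$.

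\medskip
\noindent\textit{Remark.} In Proposition~\ref{prop:regular} it is not enough that $HH^*(A)$ be a Jacobian ring. Consider matrix factorizations of $z^{2n}$, $n\geq2$, equivariant under $z\mapsto-z$. This category is smooth and proper. By the orbifold formulas of~\cite{PV,Shk}, its Hochschild cohomology is $\C[x]/(x^n)$ with $x=z^2$, while its even and odd Hochschild homology have dimensions $1$ and $n-1$. For $D\otimes A_W$ with $\dim\Jac(W)=n$, both dimensions would be divisible by $n$. This category is not Calabi-Yau, so it does not answer Question~\ref{q}.

\section{Equivalences of pairs $(A,\zeta)$}\label{sec:equivalences}

In this section we lift isomorphisms of $F$-manifolds, and then of Frobenius manifolds, to Morita equivalences. Let $W(x)$ and $W'(x')$ be isolated singularities in the same number $N$ of variables, with unfoldings $F$ and $F'$ as above.

\paragraph{Isomorphisms of $F$-manifolds.}
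The following lemma is classical for analytic germs; see~\cite[\S19]{AGV} and~\cite{Her}. We include a proof for formal germs.

\begin{Lemma}\label{lem:generating}
Let $\sigma:M_W\to M_{W'}$ be an isomorphism of $F$-manifolds.
\begin{itemize}
\item[(a)] There is a family of coordinate changes $x'=\varphi(x,s)$ with $F'(\varphi(x,s),\sigma(s))=F(x,s)$.
\item[(b)] The map $\sigma$ is determined by its differential $d\sigma_0:\Jac(W)\to\Jac(W')$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) Identify the bases by $\sigma$. The two singularities have isomorphic Jacobian rings, and hence the same corank. By the Morse lemma with parameters we may assume that both vanish to third order. We are given an $R$-algebra isomorphism $\Jac(F')\to\Jac(F)$ which takes $v(F')$ to $v(F)$. Any lift of it to a map $R[[x']]\to R[[x]]$ is an isomorphism, as one checks on cotangent spaces.

After this change of coordinates, $F$ and $F'$ have the same critical ideal $I$, and all partial derivatives of $F'-F$, in $x$ and in $s$, lie in $I$. The ideal $I$ is generated by part of a coordinate system, and $F'-F$ vanishes at the origin. So $F'-F\in I^2$. Write $F'-F=p^{T}bp$, where $p$ is the column vector of the $\partial_{x_i}F$ and $b$ is a matrix. Taylor's formula reads
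\[ F(x+w,s)=F(x,s)+p^Tw+w^TQ(x,w,s)w, \]
where the matrix $Q$ vanishes at the origin. The equation $c+c^TQ(x,cp,s)c=b$ can therefore be solved for a matrix $c$ by iteration. The coordinate change $x\mapsto x+cp$ transforms $F$ into $F'$.

(b) Let $\sigma$ be an automorphism of $M_W$ with $d\sigma_0=\mathrm{id}$. Then $\sigma=\exp(v)$ for a vector field $v$ which vanishes to second order. The flow of $v$ preserves the product, since it does so at all integer times and is polynomial in time to each order. So the cotangent lift of $v$ is tangent to the spectrum of $\Jac(F)$, which is the smooth Lagrangian in $T^*M_W$ generated by $F$. The Hamiltonian of this lift is therefore constant on the Lagrangian. Its restriction is $v(F)$, which vanishes at the origin. Hence $v(F)=0$ and $v=0$.
\end{proof}

\paragraph{Kernels of equivalences.}
By~\cite[Sections 5 and 6]{Dyc}, a Morita equivalence $\Phi:\MF(W)\to\MF(W')$ is given by a kernel $P$, a finite rank matrix factorization of $W'(x')-W(x)$ over $\C[[x,x']]$. The kernel of the identity is the Koszul factorization of the diagonal. Composition with $\Phi$ and (D) show that multiplication by functions gives isomorphisms
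\begin{equation}\label{eq:kernel}
\Jac(W)\xrightarrow{\ \cong\ }\End^*(P)\xleftarrow{\ \cong\ }\Jac(W').
\end{equation}
The resulting map from left to right is the action $\Phi_*$ on Hochschild cohomology.

\begin{Proposition}\label{prop:kernel}
There is an isomorphism of $F$-manifolds $\sigma:M_W\to M_{W'}$ with $d\sigma_0=\Phi_*$. For any $\varphi$ as in Lemma~\ref{lem:generating}(a), the functor $\Phi$ is isomorphic to the push-forward along $\varphi(-,0)$ or to its shift.
\end{Proposition}

\begin{proof}
We construct, order by order in $s$, a map $\sigma$ and a deformation $\cP$ of $P$ whose differential satisfies
\begin{equation}\label{eq:family}
d_\cP^2=F'(x',\sigma(s))-F(x,s).
\end{equation}
Given a solution modulo $(s)^r$, the error in degree $r$ is a closed even endomorphism of $P$, with coefficients in $(s)^r/(s)^{r+1}$. By \eqref{eq:kernel}, a correction of $\sigma$ in degree $r$ makes it exact. A correction of $d_\cP$ then removes it.

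Since $\End^*(P)$ is even, $\End^*(\cP)$ is a free $R$-module with fiber $\End^*(P)$. Differentiating \eqref{eq:family} shows that all partial derivatives of its right hand side vanish in $\End^*(\cP)$. The derivatives in $x$ and $x'$ give $R$-algebra maps
\[ \Jac(F)\longrightarrow\End^*(\cP)\longleftarrow\sigma^*\Jac(F'), \]
which are isomorphisms by Nakayama's lemma. The derivatives in $s$ show that they match $v(F)$ with $d\sigma(v)(F')$. So $\sigma$ is an isomorphism of $F$-manifolds, and $d\sigma_0=\Phi_*$.

Changing the variables $x'$ by $\varphi$, we may assume that $\cP$ is a factorization of
\[ F(x',s)-F(x,s)=\sum_{i=1}^N a_ib_i,\qquad a_i=x_i'-x_i,\quad b_i|_{x'=x}=\partial_{x_i}F .\]
We must show that $P$ is the kernel of the identity, up to shift. As $\Jac(F)$ is regular of dimension $\nu$, the functions $a_i,b_i$ extend to a coordinate system $(a,b,c)$ of $\C[[x,x',s]]$, with $c=(c_1,\dots,c_\nu)$. In these coordinates the $a_i$ and $b_i$ are partial derivatives of the potential, so they vanish in $\End^*(\cP)$. The map $\C[[c]]\to\End^*(\cP)$ is thus surjective. It is an isomorphism, since the target has Krull dimension $\nu$.

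It follows that $c$ is a regular sequence both on the endomorphism complex of $\cP$ and on its cohomology. So the factorization $\cP_0=\cP/(c)$ has $\End^*(\cP_0)=\C$. By (K), every factorization of $\sum a_ib_i$ over $\C[[a,b]]$ is homotopy equivalent to a sum of shifts of the Koszul factorization $\{a,b\}$. Hence $\cP_0$ is a single shift of it. Now $\cP$ is a deformation of $\cP_0$ over $\C[[c]]$ with constant potential, and $\End^{\odd}(\cP_0)=0$. Such a deformation is trivial. So $\cP$ is homotopy equivalent to a shift of $\{a,b\}$, and at $s=0$ this is the Koszul factorization of the diagonal.
\end{proof}

\begin{Corollary}\label{cor:aut}
Every Morita autoequivalence of $\MF(W)$ is, up to shift, induced by a change of coordinates which preserves $W$. Only the identity and the shift act trivially on Hochschild cohomology. The group of isomorphism classes of autoequivalences is finite.
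\end{Corollary}

\begin{proof}
The first claim is contained in Proposition~\ref{prop:kernel}. If $\Phi_*=\mathrm{id}$, then $\sigma=\mathrm{id}$ by Lemma~\ref{lem:generating}(b), and we may take $\varphi=\mathrm{id}$. This proves the second claim.

Let $J$ be the Jacobian ideal, and choose $r$ with $(x)^{r}\subset J^2$. The $r$-jets of coordinate changes which fix the $r$-jet of $W$ form an algebraic group acting on $\Jac(W)$. A vector field $v$ in its Lie algebra satisfies $v(W)\in J^2$. The $\partial_iW$ are a regular sequence, so the coefficients of $v$ lie in $J$, and $v$ acts by zero on $\Jac(W)$. The image of the group is therefore finite. With the first two claims, this proves the third.
\end{proof}

\paragraph{Lifting isomorphisms of Frobenius manifolds.}
If $A$ satisfies the conditions of Theorem~\ref{thm:recognition}, then $HH_*(A)$ lies in a single parity, which we call the parity of $A$. A Morita equivalence $\Phi$ identifies versal deformations and their negative cyclic homology. It thus induces an isomorphism of $F$-manifolds with differential $\Phi_*$, and it transports primitive forms. We count equivalences up to isomorphism.

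\begin{Theorem}\label{thm:strong}
Let $A$ and $A'$ satisfy the conditions of Theorem~\ref{thm:recognition} and have the same parity.
\begin{itemize}
\item[(a)] Every isomorphism of $F$-manifolds $M_A\to M_{A'}$ is induced by exactly two Morita equivalences. They differ by the shift.
\item[(b)] Let $\zeta$ and $\zeta'$ be categorical primitive forms of $A$ and $A'$. The Morita equivalences taking $\zeta$ to $\zeta'$ are in bijection with the isomorphisms between the Frobenius manifolds of $(A,\zeta)$ and $(A',\zeta')$.
\end{itemize}
\end{Theorem}

\begin{proof}
(a) By Theorem~\ref{thm:recognition} and (K), we may take $A=A_W$ and $A'=A_{W'}$ with the same number of variables. Given $\sigma$, choose $\varphi$ as in Lemma~\ref{lem:generating}(a), and let $\Phi$ be the push-forward along $\varphi(-,0)$. Differentiating $F'(\varphi,\sigma)=F$ at $s=0$ gives $\Phi_*=d\sigma_0$. By Lemma~\ref{lem:generating}(b), $\Phi$ induces $\sigma$. By Corollary~\ref{cor:aut}, the equivalences inducing $\sigma$ are $\Phi$ and $\Phi[1]$. They are not isomorphic, because $HH^{\odd}(A)=0$.

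(b) An equivalence taking $\zeta$ to $\zeta'$ induces an isomorphism of Frobenius manifolds. Conversely, lift such an isomorphism by (a), and use the lift to identify $A$ with $A'$. Then $\zeta$ and $\zeta'$ are primitive forms in $HC^-_*(\cA)$ which define the same metric. The shift acts on $HC^-_*(\cA)$ by $-1$, so it suffices to prove that $\zeta'=\pm\zeta$.

We recall from the construction of the Frobenius manifold~\cite{ST} that $v\mapsto u\nabla_v\zeta$ is an isomorphism $\Der(R)[[u]]\to HC^-_*(\cA)$. Under it $\nabla_v$ becomes $\nabla^{\mathsf{LC}}_v-u^{-1}v\,\circ$, where $\nabla^{\mathsf{LC}}$ is the Levi-Civita connection. The same holds for $\zeta'$. So $\Psi(u\nabla_v\zeta)=u\nabla_v\zeta'$ defines an $R[[u]]$-linear automorphism $\Psi$ which commutes with all $\nabla_v$.

Any such endomorphism is a scalar in $\C[[u]]$. Indeed, modulo $u$ it is an endomorphism of the free rank one $\cO_A$-module $HH_*(\cA)$, so it is multiplication by some $\psi\in\cO_A$. The traces of the powers of a flat endomorphism do not depend on $s$. Hence the characteristic polynomial of $\psi$ has coefficients in $\C$. Since $\cO_A$ is a domain, $\psi\in\C$. Subtract $\psi$, divide by $u$, and repeat.

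Thus $\Psi=c(u)$ with $c(0)\neq0$, and $\zeta'-c(u)\zeta$ is flat. For the unit vector field $e$, the operator $u\nabla_e$ equals $-1$ modulo $u$, so it is injective. Therefore $\zeta'=c(u)\zeta$. The homogeneity axiom says that $\zeta$ and $\zeta'$ are both eigenvectors of $\nabla_{u\partial/\partial u}+\nabla_{\mathsf{Eu}}$, where $\mathsf{Eu}$ is the Euler vector field. So $u\,dc/du$ is a constant multiple of $c$, which forces $c$ to be constant. Equality of the metrics gives $c^2=1$.
\end{proof}

\end{document}
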